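# The sharp cost of sample-and-hold control for degenerate and path-dependent diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much value a controller loses if it may change its action only once every $h$ units of time. Drift and diffusion are both controlled, the diffusion may degenerate, and the data are only Lipschitz. In the Markov case the worst-case loss has exact order $h^{1/2}$; the best previous bound was $h^{1/4}$. For path-dependent problems it has exact order $(h\log(1/h))^{1/2}$. We also treat random sampling times. In particular, dynamic programming on the Brownian exit-time skeleton of Leão, Ohashi and Souza, at spatial resolution $\varepsilon$, produces $O(\varepsilon\log(1/\varepsilon))$-optimal controls.

## 1. Setting and results

### 1.1 The control problem

Let $B$ be an $m$-dimensional Brownian motion and $A$ a nonempty Polish space. A *control* is an $A$-valued process that is progressive for the augmented filtration of $B$. Consider
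$$dX^\alpha_t=b(t,X^\alpha,\alpha_t)\,dt+\sigma(t,X^\alpha,\alpha_t)\,dB_t,\qquad X^\alpha_0=x_0\in\mathbb R^d,\qquad V=\sup_\alpha E\,\Phi(X^\alpha).$$

For a càdlàg path $x$ on $[0,T]$ write $|x|^*_t=\sup_{s\le t}|x_s|$ and $|x|^*=|x|^*_T$. Path space carries the coordinate $\sigma$-field, and $\|\cdot\|_q$ is the $L^q$ norm. We assume that $\varphi=(b,\sigma)$ and $\Phi$ are measurable and that, for some $K\ge1$,
$$
\begin{aligned}
&|\varphi(t,x,a)-\varphi(t',x',a)|\le K\big(|t-t'|^{1/2}+|x_{\cdot\wedge t}-x'_{\cdot\wedge t'}|^*\big),\\
&|\varphi(t,0,a)|\le K,\qquad |\Phi(x)-\Phi(x')|\le K|x-x'|^*.
\end{aligned}\tag{H}
$$
There is no ellipticity or convexity assumption, and no regularity in $a$. A running reward can be included as an extra coordinate. The problem is *Markov* if $\varphi(t,x,a)$ depends on $x$ only through $x_t$, and $\Phi(x)$ only through $x_T$.

A *sampling rule* is a Brownian stopping time $\tau>0$ with $E\tau=1$ and a finite exponential moment. Given $h$, set $T_0=0$ and
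$$B^{(j)}_u=h^{-1/2}(B_{T_j+hu}-B_{T_j}),\quad \tau_j=\tau(B^{(j)}),\quad T_{j+1}=T_j+h\tau_j,\quad \zeta_j=(\tau_j,B^{(j)}_{\tau_j}).$$
The $\zeta_j$ are i.i.d., and we call their law $\mu$. There are two main examples.

* The rule $\tau\equiv1$ gives the **uniform grid**.
* The exit time from a centred cube, sized so that $E\tau=1$, gives the **exit-time skeleton** of [LOS2] at resolution $\varepsilon\asymp\sqrt h$. For $m=1$ this is also the skeleton of [LOS1].

A *sampled control* equals $a_j=\pi_j(\zeta_0,\dots,\zeta_{j-1})$ on $[T_j,T_{j+1})$, with $\pi_j$ Borel. Let $V_h$ be the supremum of $E\Phi(X^\alpha)$ over sampled controls. In a *randomized* sampled control, the $\pi_j$ may also depend on a random variable $U$ independent of $B$.

Throughout, $0<h\le\min(T,1/2)$. Constants $C,c>0$ depend only on $K,T,d,m,|x_0|$ and $\tau$.

### 1.2 Previous results

For Markov problems on the uniform grid, Krylov [Kr] proved $V-V_h\le Ch^{1/6}$. Jakobsen, Picarelli and Reisinger [JPR] improved this to $Ch^{1/4}$ and explained that their truncation-error method can go no further. To my knowledge this is the best general bound. It is the limiting term in the error analysis of [PR]. Order $1/2$ is known under special structure, for example for linear-convex problems [RSTZ].

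For path-dependent problems, Dolinsky [Do] and Tan [Ta] obtained order $1/8$ for related schemes with state-independent coefficients. Fischer and Nappo [FN] obtained a rate for delay equations. Bokanowski, Chassagneux, Li and Reisinger [BCLR] recently proved order $1/4$ in a McKean–Vlasov setting. They assume an uncontrolled diffusion coefficient and a convexity condition, but less time regularity than (H).

Leão, Ohashi and Souza [LOS1] compute near-optimal controls by dynamic programming on a Brownian skeleton, and they leave the rate open. In [LOS2] they obtain a rate when only the drift is controlled, under a convexity assumption. The general case is again left open there.

### 1.3 New results

Put
$$r_h=\begin{cases}\sqrt h&\text{for Markov problems and any sampling rule,}\\ \sqrt{h\log(1/h)}&\text{for path-dependent problems and the uniform grid,}\\ \sqrt h\,\log(1/h)&\text{for path-dependent problems and any sampling rule.}\end{cases}$$

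**Theorem 1 (sharp rates).** *Under (H), $0\le V-V_h\le Cr_h$.*

*Each of the three bounds is optimal. That is, $V-V_h\ge cr_h$ for all small $h$ in each of these cases:*

1. *a fixed Markov problem and every sampling rule;*
2. *a fixed path-dependent problem and the uniform grid;*
3. *the same path-dependent problem and a suitable sampling rule.*

The upper bounds follow from an approximation of laws that does not involve the payoff.

**Theorem 2 (coupling).** *For every control $\alpha$ there are Brownian motions $W,B$ on one probability space, and a randomized sampled control $\hat\alpha$ for $B$, such that*
$$\big\|\,|X^\alpha(W)-X^{\hat\alpha}(B)|^*\big\|_2\le Cr_h$$
*in the two path-dependent cases, and $\sup_t\|X_t^\alpha(W)-X_t^{\hat\alpha}(B)\|_2\le C\sqrt h$ in the Markov case.*

Conditionally on $U$, the control $\hat\alpha$ is a sampled control, so $E\Phi(X^{\hat\alpha})\le V_h$. Thus Theorem 2 implies the upper bounds in Theorem 1.

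We next turn to computation. Let $n_h=\lceil2T/h\rceil$. For a sampled control, let $\bar X$ be the step path on $[0,T]$ that starts at $x_0$ and, for each $j<n_h$ with $T_{j+1}\le T$, jumps at $T_{j+1}$ by
$$b(T_j,\bar X,a_j)(T_{j+1}-T_j)+\sigma(T_j,\bar X,a_j)(B_{T_{j+1}}-B_{T_j}).$$
Let $\bar V_h=\sup E\Phi(\bar X)$, again over sampled controls. This finite-horizon problem is solved by backward recursion over histories $o$ of actions and noises:
$$\mathbb V_{n_h}=\Phi(\bar X),\qquad \mathbb V_j(o)=\sup_{a\in A}\int\mathbb V_{j+1}(o,a,\zeta)\,\mu(d\zeta).$$
This is the algorithm of [LOS2], run for about twice as many steps so that the skeleton reaches $T$ with high probability.

**Theorem 3 (computing near-optimal controls).** *Under (H), $|V-\bar V_h|\le Cr_h$. Every $\epsilon$-optimal control for $\bar V_h$ is $(\epsilon+Cr_h)$-optimal for $V$.*

For $\gamma$-Hölder payoffs, as in [LOS1], the same proofs give the bound $Cr_h^\gamma$. Section 7 treats fractional noise and McKean–Vlasov dynamics.

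We do not decide whether the logarithm is needed for the exit-time skeleton itself. We also do not treat the coordinatewise skeleton used in [LOS1] for $m>1$, which was replaced in [LOS2].

### 1.4 Method

The sampled controller does not approximate $\alpha(B)$. Instead it generates a virtual Brownian motion $W$ from its observations, in such a way that the trajectory of $\alpha(W)$ stays close to the real one. Given the past of $W$, the offset between the two trajectories has an exactly prescribed law of width $\sqrt h$. Errors therefore do not accumulate.

On the uniform grid this law is Gaussian. For general sampling rules it is a special kernel that stays positive under deconvolution.

Several classical ideas enter:

* Posterior sampling is the Diaconis–Fill coupling of intertwined chains [DF].
* Completing a martingale to a Gaussian is standard in martingale central limit theorems [Bo].
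* The rounding in Section 3 follows the floating-variable idea of Bárány and Grinberg [BG].
* Evaluating coefficients along a nearby path is akin to Krylov's shaking of coefficients.

## 2. The common framework

**Lemma 1 (stability).** *Let $B$ be a Brownian motion and $\alpha$ an $A$-valued progressive process in some filtration. Let $Y=x_0+\int\hat b\,dt+\int\hat\sigma\,dB$ in that filtration. If $|(\hat b_t,\hat\sigma_t)-\varphi(t,Y,\alpha_t)|\le e_t$, where $e$ need not be adapted, then*
$$\big\||Y-X^\alpha|^*\big\|_2^2\le C\,E\int_0^Te_t^2\,dt .$$

*Proof.* By (H) and Doob's inequality, $u(t)=\||Y-X^\alpha|_t^*\|_2^2$ satisfies $u(t)\le C\int_0^tu+CE\int_0^Te^2$. Apply Gronwall's lemma, after localization. ∎

**Lemma 2 (posterior sampling).** *Let $\mathbf P$ be a probability measure on a Polish space, $\xi(\omega)$ a random vector, and $\rho_\omega$ a measurable family of positive probability densities. Suppose that $\tilde Z$ has density*
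$$\tilde\rho(z)=\int\rho_\omega(z-\xi(\omega))\,\mathbf P(d\omega).$$
*Given $\tilde Z$, draw $\omega$ from the law $\rho_\omega(\tilde Z-\xi(\omega))\,\mathbf P(d\omega)/\tilde\rho(\tilde Z)$. Then $\omega$ has law $\mathbf P$, and, given $\omega$, the vector $\tilde Z-\xi(\omega)$ has density $\rho_\omega$.*

*Proof.* The joint law of $(\tilde Z,\omega)$ is $\rho_\omega(z-\xi(\omega))\,dz\,\mathbf P(d\omega)$. ∎

**The virtual process.** Fix a control $\alpha$ and a step $\delta\in[h/3,h]$. Put $t_n=n\delta$ and $N=\lfloor T/\delta\rfloor$. For a Brownian motion $W$, define $X=X(W)$ on $[0,T]$ by $X_0=x_0$ and
$$dX_t=b(t_n,X,\alpha_t(W))\,dt+\sigma(t_n,X,\alpha_t(W))\,dW_t,\qquad t_n\le t<t_{n+1}.$$
We call $[t_n,t_{n+1})$ *block $n$*. For every $a$, the coefficient $\varphi(t_n,X,a)$ is bounded by
$$R_n=K(1+|X|^*_{t_n}).$$
The sequence $R_n\ge1$ is nondecreasing. The usual moment estimates give $\|R_N\|_q\le C_q$ and $\|\sup_{s\le r\le t}|X_r-X_s|\|_q\le C_q\sqrt{t-s}$. Lemma 1 then yields
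$$\big\||X-X^\alpha(W)|^*\big\|_2\le C\sqrt h.\tag{1}$$

We regard $\alpha$ and $X$ as non-anticipative Borel functions of $W$. Conditional statements about $W|_{[0,t_n]}$ hold for Wiener-almost every past. This suffices, because the constructed past will always have Wiener law.

Both constructions proceed in stages, and stage $n$ generates $W$ on block $n$. All auxiliary draws use fresh independent uniform variables, collected in $U$.

Each construction also produces a process $Y=x_0+\int\hat b\,dt+\int\hat\sigma\,dB$, adapted to the filtration of $(U,B)$. Its coefficients are bounded by $R_N$, so $\||Y|^*\|_4\le C$. On an *idle* interval, $\hat\alpha$ is a fixed action and $Y$ is constant. There we can take $e_t=K(1+|Y|^*)$ in Lemma 1.

By (1), it remains to compare $Y$ with $X$ and with $X^{\hat\alpha}(B)$. Note that $W$ is a Brownian motion only in its own filtration. All martingale estimates for $X$ are made in that filtration.

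## 3. Proof of Theorem 2 on the uniform grid

Take $\delta=h$ and $\ell=d+d^2$. Put $g_i(a)=(b,\sigma\sigma^\top)(t_i,X,a)\in\mathbb R^\ell$.

### 3.1 Choosing the actions

We use the Shapley–Folkman lemma [St]. It says that a sum of points from the convex hulls of $\ell+1$ subsets of $\mathbb R^\ell$ can be rewritten as such a sum in which at least one point belongs to its original set.

Keep a waiting list of blocks, where block $i$ carries a point $y_i\in\operatorname{conv}g_i(A)$. At the start of stage $n$, for $1\le n<N$, add block $n-1$ with
$$y_{n-1}=\frac1h\int_{t_{n-1}}^{t_n}g_{n-1}(\alpha_t(W))\,dt.$$
This point lies in $\operatorname{conv}g_{n-1}(A)$, since in finite dimension a mean lies in the convex hull of the range.

If the list now has $\ell+1$ entries, change their points, without changing the sum, so that one of them equals $g_i(a)$ for some $a\in A$. Remove that block and *play* it. This means that on $[t_n,t_{n+1})$ we set $\hat\alpha=a$ and give $Y$ the coefficients
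$$(\hat b_n,\hat\sigma_n)=\varphi(t_i,X,a).$$
The stages $n\le\ell$ and the final interval $[t_N,T]$ are idle.

These choices can be made as Borel functions of $W|_{[0,t_n]}$. Indeed, by Carathéodory's theorem each $y_i$ can be encoded by $\ell+1$ actions and weights. The admissible choices then form a Borel set with nonempty sections. Apply the Jankov–von Neumann selection theorem [BS, Prop. 7.49] and modify on a null set.

The points played, together with the points still waiting, always sum to the points added. After a play, at most $\ell$ blocks wait. Write $b_s$ for the drift of $X$. For $t\in[t_n,t_{n+1}]$ and $n<N$ we obtain
$$\Big|\int_0^tb_s\,ds-h\sum_{j\le n}\hat b_j\Big|\le(\ell+1)hR_n,\qquad 0\le\langle X\rangle_t-h\sum_{j\le n}\hat\sigma_j\hat\sigma_j^\top\le(\ell+1)hR_n^2I.\tag{2}$$

### 3.2 Generating $W$

Set $\Lambda_n=(\ell+2)R_n^2$ and $\Lambda_{-1}=0$. Define
$$\Sigma^n_t=h\Lambda_nI+h\sum_{j\le n}\hat\sigma_j\hat\sigma_j^\top-\langle X\rangle_t,\qquad t\in[t_n,t_{n+1}].$$
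By (2), $hI\le\Sigma^n_t\le h\Lambda_nI$.

Start from $Z_0=0$ and $\Sigma^{-1}_0=0$. We maintain the following property:

> $W|_{[0,t_n]}$ has Wiener law, and given this path, $Z_n$ has law $\mathcal N(0,\Sigma^{n-1}_{t_n})$.

At stage $n$, choose the action as in §3.1 and observe the increment of $B$. Draw a fresh standard Gaussian vector $\chi_n$ and put
$$\tilde Z=Z_n+\hat\sigma_n(B_{t_{n+1}}-B_{t_n})+\sqrt{h(\Lambda_n-\Lambda_{n-1})}\;\chi_n.$$
Given $W|_{[0,t_n]}$, this vector has law $\mathcal N(0,\Sigma^n_{t_n})$.

Let $\psi_\Sigma$ be the density of $\mathcal N(0,\Sigma)$. Let $\mathbf P$ be Wiener measure for the continuation of $W$ over block $n$, and let $\xi_t$ be the martingale part of $X_t-X_{t_n}$. Since $d\Sigma^n_t=-d\langle\xi\rangle_t$, Itô's formula and the heat equation show that $\psi_{\Sigma^n_t}(z-\xi_t)$ is a local martingale under $\mathbf P$. It is bounded, so
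$$\psi_{\Sigma^n_{t_n}}(z)=\int\psi_{\Sigma^n_{t_{n+1}}}(z-\xi_{t_{n+1}})\,d\mathbf P .$$

Now use Lemma 2, conditionally on $W|_{[0,t_n]}$, to draw the continuation of $W$. Put $Z_{n+1}=\tilde Z-\xi_{t_{n+1}}$. The property then holds for $n+1$. After $t_N$, continue $W$ independently.

Thus $W$ is a Brownian motion. The action at stage $n$ uses only $U$ and earlier increments of $B$, so $\hat\alpha$ is a randomized sampled control.

### 3.3 Comparing $Y$ with $X$

The sum $\Xi_n=\sum_{j<n}\sqrt{h(\Lambda_j-\Lambda_{j-1})}\,\chi_j$ is a martingale in the filtration of the stages. Hence $\Xi^*=\max_n|\Xi_n|$ satisfies $\|\Xi^*\|_2\le C\sqrt h$. By the recursion for $Z_n$ and by (2),
$$|Y_{t_n}-X_{t_n}-(Z_n-\Xi_n)|\le(\ell+1)hR_N.$$

For $n\ge1$ the vector $\hat Z_n=(\Sigma^{n-1}_{t_n})^{-1/2}Z_n$ is standard Gaussian; put $\hat Z_0=0$. With $I_n=[t_n,t_{n+1}\wedge T]$, define
$$G_n=1+|\hat Z_n|+h^{-1/2}\sup_{t\in I_n}\big(|B_t-B_{t_n}|+|X_t-X_{t_n}|/R_n\big).$$
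These variables have uniformly sub-Gaussian tails, so $\|G_n\|_q\le C\sqrt q$. For $t\in I_n$ we have
$$|Y_t-X_t|\le C\sqrt h\,R_NG_n+\Xi^*.$$
Moreover $\|\max_nG_n\|_q\le C(N+1)^{1/q}\sqrt q$. Taking $q=4+\log(1/h)$ and using Hölder's inequality, we get
$$\sup_t\|Y_t-X_t\|_2\le C\sqrt h,\qquad \big\||Y-X|^*\big\|_2\le C\sqrt{h\log(1/h)}.\tag{3}$$

### 3.4 Comparing $Y$ with $X^{\hat\alpha}$

A single block may wait for a long time, but the total waiting time is bounded. For $i<N$, let $\vartheta_i$ be the right endpoint of the interval on which block $i$ is played, or $T$ if it is never played. This is a stopping time of $W$. Each time $s$ lies in at most $\ell+2$ of the intervals $[t_i,\vartheta_i)$, so
$$\sum_i(\vartheta_i-t_i)\le(\ell+2)T.$$
Put $\Delta_i=(\vartheta_i-t_i)^{1/2}+\sup_{t_i\le s\le\vartheta_i}|X_s-X_{t_i}|$. Doob's inequality gives
$$\sum_iE\Delta_i^2\le C\,E\Big[R_N^2\sum_i(\vartheta_i-t_i)\Big]\le C.$$

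While block $i$ is played, (H) allows the choice $e_t=K(\Delta_i+|Y-X|^*)$ in Lemma 1. In the Markov case it allows $e_t=K(\Delta_i+|Y_t-X_t|)$.

Each block is played for time at most $h$, and the total idle time is at most $(\ell+2)h$. With (3) we obtain $E\int_0^Te_t^2\,dt\le Cr_h^2$. Lemma 1, (1) and (3) prove Theorem 2 on the uniform grid. ∎

## 4. Proof of Theorem 2 for any sampling rule

The increments are no longer Gaussian, and the real and virtual clocks now differ. We therefore use an offset in time and space, of dimension $D=d+1$.

### 4.1 A kernel that stays positive under deconvolution

Let $\mathcal C$ be the set of pairs $\mathbf c=(v,s)\in\mathbb R^D\times\mathbb R^{D\times m}$ with $|v|\le2$ and $|s|\le1$, in Euclidean norms. For $\zeta=(u,y)$ write $\mathbf c\zeta=vu+sy$. Define
$$L_{\mathbf c}f=-v\cdot\nabla f+\tfrac12\operatorname{tr}(ss^\top\nabla^2f),\qquad M_{\mathbf c}f(z)=E\int_0^\tau f(z-vu-sB_u)\,du .$$

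Put $\Theta=1+\tau+\sup_{u\le\tau}|B_u|$, and let $\Theta_j$ be the same functional of $B^{(j)}$. Since
$$P\Big(\sup_{u\le\tau}|B_u|>r\Big)\le P(\tau>r)+P\Big(\sup_{u\le r}|B_u|>r\Big),$$
the variable $\Theta$ has an exponential tail. Hence $\|\Theta\|_q\le Cq$.

Fix $\eta\in(0,1]$ so small that
$$E\big[\tau(e^{2\eta\sqrt D\,\Theta}-1)\big]\le\tfrac14,\qquad Ee^{\eta\sqrt D|\xi_u|}\le\tfrac32.\tag{4}$$
The second bound is required for all $u\le1/2$ and all Itô processes $\xi$ that start at $0$ and have coefficients in $\mathcal C$. This is possible because such $\xi_u$ are uniformly sub-Gaussian.

**Lemma 3.** *For each integer $p\ge2$ there is a bounded, smooth, positive probability density $\rho$ on $\mathbb R^D$ such that*
$$|\partial^k\rho|\le\eta^{|k|}\rho\quad\text{for every multi-index }k,\qquad\Big(\int|z|^p\rho(z)\,dz\Big)^{1/p}\le Cp .$$

*Proof.* Let
$$f(u)=\frac{6(u-\sin u)}{u^3}=\frac32\int_{-1}^1(1-|y|)^2e^{iuy}\,dy.$$
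Then $c\le(1+u^2)f(u)\le C$. For $j\ge1$, the derivative of $y^j(1-|y|)_+^2$ has total variation at most $Cj^2$. Integrating by parts twice gives $(1+u^2)|f^{(j)}(u)|\le Cj^2$. Hence $|f^{(j)}|\le C_0^jf$ for all $j\ge0$, with an absolute constant $C_0$.

By Leibniz's rule, $|(f^p)^{(j)}|\le(pC_0)^jf^p$. The two-sided bound on $f$ gives $\int|u|^pf^p\le C^p$ and $\int f^p\ge c^p$. So we may take
$$\rho(z)\propto\prod_{i=1}^Df\Big(\frac{\eta z_i}{pC_0}\Big)^p.\qquad∎$$

**Lemma 4.** *There are functions $\kappa_{\mathbf c}(z)$, Borel in $(\mathbf c,z)\in\mathcal C\times\mathbb R^D$, with $0\le\kappa_{\mathbf c}\le\frac43\rho$ and*
$$\int\kappa_{\mathbf c}(z-\mathbf c\zeta)\,\mu(d\zeta)-\kappa_{\mathbf c}(z)=L_{\mathbf c}\rho(z).\tag{5}$$

*Proof.* Consider the Banach space of smooth functions $f$ with
$$\|f\|_\rho=\sup_{k,z}\frac{|\partial^kf(z)|}{\eta^{|k|}\rho(z)}<\infty .$$
We have $\|\rho\|_\rho=1$. Every function in this space equals its Taylor series. Expanding each derivative gives
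$$\|f(\cdot-y)-f\|_\rho\le(e^{\eta\sqrt D|y|}-1)\|f\|_\rho.\tag{6}$$
Since $E\tau=1$, (4) and (6) show that $I-M_{\mathbf c}$ has operator norm at most $1/4$.

Put $\kappa_{\mathbf c}=\sum_{j\ge0}(I-M_{\mathbf c})^j\rho$, which is jointly Borel. Then $M_{\mathbf c}\kappa_{\mathbf c}=\rho$ and $\|\kappa_{\mathbf c}-\rho\|_\rho\le1/3$. In particular $\frac23\rho\le\kappa_{\mathbf c}\le\frac43\rho$.

By Dynkin's formula, the left side of (5) equals $M_{\mathbf c}L_{\mathbf c}\kappa_{\mathbf c}=L_{\mathbf c}M_{\mathbf c}\kappa_{\mathbf c}=L_{\mathbf c}\rho$. ∎

### 4.2 One step

Let $\lambda\le1/2$. Let $\xi$ be an Itô process on Wiener space $(\Omega,\mathbf P)$ with $\xi_0=0$ and coefficients $\mathbf c_u(\omega)\in\mathcal C$. Put
$$k(z;u,\omega)=\kappa_{\mathbf c_u(\omega)}(z-\xi_u(\omega)),\qquad \bar k(z)=\int\!\!\int_0^\lambda k(z;u,\omega)\,du\,\mathbf P(d\omega).$$
By Lemma 4, (6) and (4), we have $\bar k\le\frac43\cdot\frac32\lambda\rho\le\rho$.

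Given $Z$ with density $\rho$, define $\tilde Z$ as follows.

* With probability $1-\bar k(Z)/\rho(Z)$, *wait*: put $\tilde Z=Z$.
* Otherwise, *move*. Draw $(u,\omega')$ with law proportional to $k(Z;u,\omega')\,du\,\mathbf P(d\omega')$. Take an independent $\zeta\sim\mu$ and put $\tilde Z=Z+\mathbf c_u(\omega')\zeta$.

**Lemma 5.** *The vector $\tilde Z$ has density $\int\rho(z-\xi_\lambda)\,d\mathbf P$.*

*Proof.* By construction its density is
$$\rho(z)-\bar k(z)+\int\!\!\int_0^\lambda\!\!\int k(z-\mathbf c_u\zeta;u,\omega)\,\mu(d\zeta)\,du\,d\mathbf P.$$
By (5), this equals $\rho(z)+\int\!\int_0^\lambda(L_{\mathbf c_u}\rho)(z-\xi_u)\,du\,d\mathbf P$. Itô's formula gives the claim. ∎

### 4.3 The construction

Take $\delta=T/\lceil2T/h\rceil$, so that $t_N=T$, and put $\lambda=\delta/h$. Fix an integer $p\ge8$ and the density $\rho$ of Lemma 3.

Given $w=W|_{[0,t_n]}$, write its continuation as $(w\otimes\omega)_{t_n+hu}=w_{t_n}+\sqrt h\,\omega_u$. Under Wiener measure for $\omega$,
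$$\xi_u=\Big(u,\ \frac{X_{t_n+hu}-X_{t_n}}{R_n\sqrt h}\Big),\qquad 0\le u\le\lambda,$$
is an Itô process with coefficients in $\mathcal C$. With $a=\alpha_{t_n+hu}(w\otimes\omega)$, these coefficients are
$$v=\big(1,\ \sqrt h\,b(t_n,X,a)/R_n\big),\qquad s=\big(0,\ \sigma(t_n,X,a)/R_n\big).$$

Start with $Z_0\sim\rho$ and $J_0=0$; the counter $J_n$ records how many sampling intervals have been used. At stage $n<N$, apply §4.2 with $Z=Z_n$ and $\zeta=\zeta_{J_n}$.

* If the step waits, put $J_{n+1}=J_n$.
* If it moves with $(u,\omega')$, put $J_{n+1}=J_n+1$. On $[T_{J_n},T_{J_n+1})$, hold the action $a=\alpha_{t_n+hu}(w\otimes\omega')$ and give $Y$ the coefficients $\varphi(t_n,X,a)$.

In both cases, then draw $\omega$ by Lemma 2 with $\rho_\omega=\rho$. Extend $W$ by $\omega$ and put $Z_{n+1}=\tilde Z-\xi_\lambda(\omega)$. Write $S_n=T_{J_n}$. The time after $S_N$ is idle.

To check admissibility, let $\mathcal H_j=\sigma(U,\zeta_0,\dots,\zeta_{j-1})$. By induction, $J_n$ is an $(\mathcal H_j)$-stopping time, and the earlier stages and the decision at stage $n$ are $\mathcal H_{J_n}$-measurable. So $\hat\alpha$ is a randomized sampled control. Also, $(\zeta_{J_n},\Theta_{J_n})$ is independent of $\mathcal H_{J_n}$ and has the law of $(\zeta_0,\Theta_0)$.

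Lemmas 5 and 2 now show by induction:

> $W|_{[0,t_n]}$ has Wiener law, and $Z_n$ is independent of it with density $\rho$.

### 4.4 Estimates

Write $Z_n=(Z_n^0,Z_n')\in\mathbb R\times\mathbb R^d$. Summing the increments gives
$$S_n-t_n=h(Z^0_n-Z^0_0),\qquad Y_{S_n}-X_{t_n}=\sqrt h\sum_{i<n}R_i(Z'_{i+1}-Z'_i).$$
Define
$$G_n=|Z_0|+|Z_n|+\Theta_{J_n},\qquad Q=\sum_{i=1}^N(R_i-R_{i-1})|Z_i|,$$
$$\nu(t)=\max\{n\le N:S_n\le t\},\qquad\theta(t)=t_{\nu(t)}.$$
If $\nu(t)=n<N$, then $t$ lies in the sampling interval started at stage $n$. If $\nu(t)=N$ and $t\le T$, then $S_N\le t\le t_N$ and $Y_t=Y_{S_N}$. In either case, summation by parts gives
$$|t-\theta(t)|\le hG_{\nu(t)},\qquad |Y_t-X_{\theta(t)}|\le\sqrt h\,(R_NG_{\nu(t)}+Q),\qquad t\le T.\tag{7}$$

We have $G_n\ge1$ and $\|G_n\|_p\le Cp$. Since $\sum_i(R_i-R_{i-1})/R_i^2\le1$, Cauchy–Schwarz gives
$$Q^2\le\sum_i(R_i-R_{i-1})R_i^2|Z_i|^2.$$
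As $Z_i$ is independent of $(R_{i-1},R_i)$, it follows that $EQ^2\le E|Z_0|^2\,ER_N^3\le Cp^2$.

The idle part of $[0,T]$ has length at most $hG_N$. By Hölder's inequality it contributes at most $Cph$ to $E\int_0^Te_t^2\,dt$.

**Markov case.** Take $p=8$. Fix $t\le T$ and put $d_n=1+|t-t_n|/h$. Then $\sum_nd_n^{-2}\le C$. On $\{\nu(t)=n\}$ we have $d_n\le2G_n$, so $P(\nu(t)=n)\le Cd_n^{-8}$. By Cauchy–Schwarz,
$$EG_{\nu(t)}^4\le C\sum_n\|G_n\|_8^4\,d_n^{-4}\le C,$$
$$E|X_t-X_{\theta(t)}|^2\le C\sum_n\|X_t-X_{t_n}\|_4^2\,d_n^{-4}\le Ch\sum_nd_n^{-3}\le Ch.$$
With (7), this gives
$$E\big[|t-\theta(t)|+|Y_t-X_{\theta(t)}|^2+|Y_t-X_t|^2\big]\le Ch.$$
For $t<S_N$ take $e_t=K(|t-\theta(t)|^{1/2}+|Y_t-X_{\theta(t)}|)$. Lemma 1 and (1) finish this case.

**Path-dependent case.** Take $p=8+\lceil\log(1/h)\rceil$, so that $(N+1)^{1/p}\le C$. Then $G=\max_nG_n$ satisfies $\|G\|_p\le Cp$. Write
$$\operatorname{osc}(x;r)=\sup\{|x_t-x_s|:s,t\in[0,T],\ |t-s|\le r\}.$$

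Let $X^\circ=\int R^{-1}dX$, where $R=R_n$ on block $n$. Summation by parts gives $\operatorname{osc}(X;r)\le R_N\operatorname{osc}(X^\circ;r)$.

The coefficients of $X^\circ$ are bounded by $1$. Its oscillation on an interval of length $hp$ therefore has $L^p$ norm at most $hp+C\sqrt p\sqrt{hp}\le Cp\sqrt h$. At most $N$ such intervals cover $[0,T]$, so $\|\operatorname{osc}(X^\circ;hp)\|_p\le Cp\sqrt h$. Furthermore,
$$\operatorname{osc}(X;hG)\le R_N(1+G/p)\operatorname{osc}(X^\circ;hp).$$
Hölder's inequality and (7) now give
$$\|\operatorname{osc}(X;hG)\|_2+\big\||Y-X|^*\big\|_2\le Cp\sqrt h.\tag{8}$$
For $t<S_N$ take $e_t=K\big(\sqrt{hG}+|Y-X|^*+\operatorname{osc}(X;hG)\big)$. Lemma 1, (1) and (8) complete the proof of Theorem 2. ∎

## 5. Proof of Theorem 3

By the upper bounds of Theorem 1, it suffices to show $E|\Phi(\bar X)-\Phi(X^\alpha)|\le Cr_h$ uniformly over sampled controls.

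Let $Y$ start at $x_0$, have coefficients $\varphi(T_j,\bar X,a_j)$ on $[T_j,T_{j+1})\cap[0,T]$ for $j<n_h$, and be constant afterwards. Since $|\bar X|^*_t\le|Y|^*_t$, every moment of $|Y|^*$ is bounded. Let $j(t)$ be the index of the sampling interval containing $t$. For $t<T_{n_h}$,
$$|t-T_{j(t)}|^{1/2}+|Y_t-\bar X_t|\le C\sqrt h\,(1+|Y|^*)\,\Theta_{j(t)}.\tag{9}$$

After $T_{n_h}$ we have $Y=\bar X$. A fourth-moment bound gives $P(T_{n_h}<T)\le Ch^2$. So the times after $T_{n_h}$ contribute at most $Ch$ to $E\int e_t^2\,dt$.

In the path-dependent cases, bound $\Theta_{j(t)}$ by $\max_{j<n_h}\Theta_j$. The $L^4$ norm of this maximum is at most $C\log(1/h)$ in general. On the uniform grid it is at most $C\sqrt{\log(1/h)}$.

In the Markov case we use Lorden's inequality [Lo]: the expected overshoot of the sequence $(T_j)$ over any level is at most $hE\tau^2$. With Wald's identity, it shows that an interval of length $hs$ contains on average at most $s+E\tau^2$ sampling times. Since $(\Theta_j,\tau_j)$ is independent of $T_j$,
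$$E\Theta_{j(t)}^4=\sum_jE\big[\Theta_j^4\,1_{\{t-h\tau_j<T_j\le t\}}\big]\le E\big[\Theta^4(\tau+E\tau^2)\big]\le C.$$

In every case, (9) and (H) give $E\int e_t^2\,dt\le Cr_h^2$ and $E|\Phi(\bar X)-\Phi(Y)|\le Cr_h$. Lemma 1 finishes the proof. ∎

## 6. The lower bounds in Theorem 1

### 6.1 A Markov example

Take $A=[-1,1]^2\subset\mathbb C$, $x_0=0$ and
$$dX^1=dB^1,\qquad dX^2=-|e^{iX^1}-\alpha|\,dt,\qquad\Phi(x)=x^2_T.$$
Then $V=0$.

The measure $\mathfrak m=E\int_0^\tau1_{\{B^1_u\in\,\cdot\,\}}du$ is an atomless probability. Whatever action is held, the triangle inequality shows that the conditional expected loss over one sampling interval is at least
$$\frac h2\iint\big|e^{i\sqrt h\,y}-e^{i\sqrt h\,y'}\big|\,\mathfrak m(dy)\,\mathfrak m(dy')\ge ch^{3/2}.$$
By Wald's identity, on average at least $T/h$ intervals start in $[0,T]$. By Lorden's inequality, the expected loss on the part of the last interval beyond $T$ is at most $3hE\tau^2$. Thus $V-V_h\ge c\sqrt h-Ch$, which proves case 1.

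### 6.2 A path-dependent example

Take $m=2$, $A=[-1,1]$, $x_0=0$ and
$$dX^1=dB^1,\qquad dX^2=\alpha\,dB^1,\qquad \Phi(x)=-\sup_{t\le T}\big||x^1_t|-\Gamma_t\big|,\qquad\Gamma_t=x^2_t-\min_{s\le t}x^2_s.$$
For $\alpha=\operatorname{sgn}B^1$, Tanaka's formula and Skorokhod's lemma give $\Phi=0$. Hence $V=0$.

**A crossing within one interval forces a loss.** Suppose that $B^1_{T_j}\ge\varrho>0$, $B^1_{T_{j+1}}\le-\varrho$ and $T_{j+1}\le T$. Let $s$ be the first zero of $B^1$ in this interval, and let $s'$ be a minimum point of $B^1$ on $[s,T_{j+1}]$.

* If $a_j\le0$, then $\Gamma_s\ge\Gamma_{T_j}$, while $|B^1|$ falls by at least $\varrho$ between these times.
* If $a_j>0$, then $\Gamma_{s'}\le\Gamma_s$, while $|B^1|$ rises by at least $\varrho$ between these times.

In both cases $\Phi\le-\varrho/2$.

**Such crossings occur.** Let $\tau$ be either $1$ or the exit time of $B^2$ from $(-1,1)$. Both rules are independent of $B^1$ and satisfy $E\tau^{-1/2}<\infty$.

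For $r\ge1$ put $q=P(B^1_\tau\le-2r-1)$. For the first rule, $q\ge e^{-Cr^2}$. For the second,
$$q\ge P(\tau\ge r)\,P(B^1_1\le-3\sqrt r)\ge e^{-Cr}.$$
So for small $h$ we have $q\ge\sqrt h$, with $r=c\sqrt{\log(1/h)}$ for the first rule and $r=c\log(1/h)$ for the second.

Let $n=\lfloor T/(2h)\rfloor$ and $w_j=B^1_{T_j}/\sqrt h$. Define
$$E_j=\{w_j\in[r,r+1],\ w_{j+1}-w_j\le-2r-1\},\qquad S=\sum_{n/2\le j<n}1_{E_j}.$$
Given the $\tau_i$, the variable $w_j$ is centred Gaussian with variance $\tau_0+\dots+\tau_{j-1}$. For small $h$ we have $r\le\sqrt n$, so the law of large numbers gives $P(E_j)\ge cq/\sqrt n$ for $n/2\le j<n$. Hence $ES\ge cq\sqrt n\ge c$.

By convexity, the density of $w_k$ is at most $k^{-1/2}E\tau^{-1/2}$. Consecutive events $E_i,E_{i+1}$ are disjoint. For $i\ge n/2$ and $j\ge i+2$,
$$P(E_i\cap E_j)\le\frac{Cq^2}{\sqrt{n(j-i-1)}}.$$
Thus $ES^2\le ES+Cq^2n\le C(ES)^2$, and so $P(S>0)\ge c$.

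Since $P(T_n>T)\to0$, a crossing with $\varrho=r\sqrt h$ occurs before time $T$ with probability at least $c$. Therefore $V-V_h\ge cr\sqrt h$. This proves cases 2 and 3. ∎

## 7. Two extensions

### 7.1 Fractional noise

For $H\in(0,1)$ let $F_t=\int_0^t(t-s)^{H-1/2}dB_s$ be Riemann–Liouville fractional Brownian motion. Let $\varphi$ and $\Phi$ depend on the joint path $(X,F)$ and satisfy (H) in that path. This includes Lipschitz rough-volatility models with controlled diffusion. It also includes equations $dX=b\,dt+\sigma_0\,dF$ with constant $\sigma_0$, after passing to the state $X-\sigma_0F$.

**Theorem 4.** *For every sampling rule and every $\gamma<\min(H,1/2)$, we have $V-V_h\le C_{\gamma,H}h^\gamma$. On the uniform grid, no exponent larger than $\min(H,1/2)$ is possible in general.*

*Proof.* Adjoin the driving Brownian motion to the state. Run Section 4 with $p=8+\lceil\log(1/h)\rceil$, evaluating the coefficients at $(X,F(W))$ and taking $R_n=K(1+|(X,F(W))|^*_{t_n})$.

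The proof of (8) uses only the bounds $R_n$ and their moments, so it still applies. The adjoined coordinates of $X$ and $Y$ are $W$ and $B_{\cdot\wedge S_N}$. Hence $|W-B|^*\le|Y-X|^*+\operatorname{osc}(B;hG)$, and
$$\big\||W-B|^*\big\|_2\le Cp\sqrt h.$$

Integration by parts gives
$$F_t(w)=t^{H-1/2}w_t-(H-\tfrac12)\int_0^t(t-s)^{H-3/2}(w_t-w_s)\,ds.$$
Thus $|F(w)|^*\le C[w]_\beta$ for $\beta>(1/2-H)^+$, where $[\cdot]_\beta$ is the Hölder seminorm. For $\beta<\beta'<1/2$ we have the interpolation inequality
$$[w]_\beta\le[w]_{\beta'}^{\beta/\beta'}(2|w|^*)^{1-\beta/\beta'}.$$
The $\beta'$-Hölder seminorm of a Brownian motion has all moments. So Hölder's inequality gives
$$\big\||F(W)-F(B)|^*\big\|_2\le C(p\sqrt h)^{1-\beta/\beta'}\le Ch^\gamma,$$
provided $\beta$ is close to $(1/2-H)^+$ and $\beta'$ is close to $1/2$. By Kolmogorov's criterion, also $\|\operatorname{osc}(F(W);hG)\|_2\le Ch^\gamma$.

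Lemma 1 remains valid with the adapted path $F$ in the coefficients. In its two applications, $e_t$ increases by at most
$$K\big(\operatorname{osc}(F(W);hG)+|F(W)-F(B)|^*\big).$$
The exception is the idle interval, where $e_t$ increases by $K|F(B)|^*$ and the contribution is still at most $Cph$. The payoff error increases by at most $K|F(W)-F(B)|^*$. This proves the upper bound.

For sharpness when $H<1/2$, replace $X^1$ by $F^1$ in §6.1. Given the past at time $jh$, the variable $F^1_t$ is Gaussian with variance $(t-jh)^{2H}/(2H)$. The same triangle inequality then gives a total loss of at least $ch^H$. For $H\ge1/2$, use §6.1 itself. ∎

### 7.2 McKean–Vlasov dynamics

Let $\mathcal W_2$ be the Wasserstein distance for the supremum norm. Allow $\varphi$ and $\Phi$ to depend also on the law $\mathfrak n$ of the path. In (H), add $K\mathcal W_2(\mathfrak n_{\cdot\wedge t},\mathfrak n'_{\cdot\wedge t'})$ to the Lipschitz bound for $\varphi$, add $K\mathcal W_2(\mathfrak n,\mathfrak n')$ to the one for $\Phi$, and require $|\varphi(t,0,\delta_0,a)|\le K$.

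**Corollary 5.** *Randomized sampled controls lose at most $Cr_h$, with the path-dependent values of $r_h$.*

*Proof.* Given $\alpha$, freeze $\mathfrak n=\operatorname{Law}(X^\alpha)$ in the coefficients. The map $t\mapsto\mathfrak n_{\cdot\wedge t}$ is $1/2$-Hölder in $\mathcal W_2$, uniformly in $\alpha$. So the frozen coefficients satisfy (H).

Theorem 2 gives a control $\hat\alpha$ whose frozen solution $\hat X$ satisfies $\||\hat X-X^\alpha(W)|^*\|_2\le Cr_h$. Let $X'$ be the McKean–Vlasov solution under $\hat\alpha$. Then
$$\mathcal W_2\big(\mathfrak n_{\cdot\wedge t},\operatorname{Law}(X'_{\cdot\wedge t})\big)\le Cr_h+\big\||\hat X-X'|_t^*\big\|_2.$$
The Gronwall argument of Lemma 1 gives $\||\hat X-X'|^*\|_2\le Cr_h$. The Lipschitz bound for $\Phi$ completes the proof. ∎
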